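# Bistability of the symbiotic contact process in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Durrett and Yao conjectured that the symbiotic contact process on $\mathbb Z^d$ has the same threshold for survival from a finite set and for the existence of a nontrivial stationary law. We disprove this conjecture. For every $\mu<1/2$ outside a discrete set and all large $d$, there is an interval of birth rates on which a dense stationary phase coexists with a stable vacuum. This is the bistability that physicists have used as the signature of a first-order transition in the model. It arises because the birth rate at which a front stands still depends, at order $1/d$, on the direction of the front.

## 1. Introduction

In the symbiotic contact process $\xi_t$, each site of $\mathbb Z^d$ has a state in $\Sigma=\{\varnothing,A,B,AB\}$. A site lacking species $i\in\{A,B\}$ acquires it at rate $\lambda$ times the fraction of its $N=2d$ neighbours that carry $i$. A particle dies at rate $1$ if it is alone, and at rate $\mu\le1$ if it shares its site.

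The process is attractive. Let $\rho(\lambda)$ be the density of $A$'s in its upper invariant law. Let $\lambda_e$ be the threshold for this law to be nontrivial, and $\lambda_c$ the threshold for survival from a single $AB$.

### Previous results

The model is due to de Oliveira, dos Santos and Dickman [13]. For $\mu<1/2$ its mean-field equations are bistable when $2\sqrt{\mu(1-\mu)}<\lambda<1$. Sampaio Filho et al. [14] observed bistability in simulations on complete and random graphs, but not on $\mathbb Z^2$. They conjectured that the transition is first order above the upper critical dimension.

The rigorous work of Durrett and Yao [8] pointed the other way. They proved that $\lambda_c$ is of order $\sqrt\mu$ as $\mu\to0$. They also showed, in every dimension, that the process dies out at $\lambda_c$ provided $\lambda_c(\mu)<\lambda_c(1)$, and described the transition as continuous. They conjectured that $\lambda_e=\lambda_c$.

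Equality of the two thresholds is known for the two-stage contact process, which is additive (Foxall [9], Campailla and Swart [3]). Strict inequality is known for Toom's model and its relatives [5, 16], whose rules have a geometric obstruction to growth built in. First-order behaviour has been proved for threshold contact processes on trees and random regular graphs [4]. Durrett [6] recently announced discontinuous transitions for some one-dimensional models with fast stirring; that work does not give an interval of bistability. I know of no earlier proof of first-order behaviour for the symbiotic process on any $\mathbb Z^d$.

### The result

Put $G(a)=a(a+\mu)/(\mu+2\mu a+a^2)$. For $\mu<1/2$ and $2\sqrt{\mu(1-\mu)}<\lambda<1$, the equation $a=\lambda G(a)$ has three simple roots $0<a_-<a_+$. The positive ones solve $a^2-(\lambda-2\mu)a+\mu(1-\lambda)=0$. The function
$$\lambda\mapsto\int_0^{a_+}(\lambda G(a)-a)\,da$$
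has positive derivative and changes sign on this interval. Its zero $\lambda_*$ is the *Maxwell point*. Let $u_*=a_+/\lambda_*>0$ be the corresponding density. Both are analytic in $\mu$.

**Theorem 1.** *There is a set $\mathcal E\subset(0,\frac12)$, with no accumulation point in $(0,\frac12]$, such that the following holds. For each $\mu\in(0,\frac12)\setminus\mathcal E$ there are $\ell_1<\ell_2$, $C$ and $d_0$ such that, whenever $d\ge d_0$ and*
$$\lambda_*+\frac{\ell_1}{2d}\le\lambda\le\lambda_*+\frac{\ell_2}{2d}:$$

*(a) The upper invariant law is nontrivial, and $|\rho(\lambda)-u_*|\le C/d$.*

*(b) Every finite population dies out, and its extinction time has an exponential tail. From a product measure of sufficiently small density, the density decays exponentially.*

*(c) If both species also immigrate at every site at a sufficiently small positive rate, the process is not ergodic. It has a stationary law of density at least $u_*-C/d$ and another of density at most $e^{-d}$.*

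*In particular, $\lambda_c-\lambda_e\ge(\ell_2-\ell_1)/2d>0$ and $\rho(\lambda_c)\ge u_*-C/d$.*

Thus the equilibrium density is already macroscopic at the critical point studied in [8]. The proof also gives $\lambda_e\le\lambda_*+C/d$ and $\lambda_c\ge\lambda_*-C/d$ for every $\mu<1/2$ and large $d$.

The set $\mathcal E$ is the zero set of the explicit analytic function (9); I have not determined whether it is empty. The bound $d_0$ is not explicit. The theorem establishes a first-order transition in the sense of phase coexistence. It does not decide whether $\rho$ jumps exactly at $\lambda_e$.

### Method

In the mean-field limit, all smooth planar fronts stand still at $\lambda_*$; this is the equal-area rule, as in [1, 7]. Correlations between neighbours shift the standstill point by order $1/d$, and we show that the shift depends on the direction. Between two such points, each phase invades the other in some pair of opposite directions, so each erodes islands of the other.

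This mechanism is Toom's [16]; see also [2, 12]. Here the anisotropy comes only from fluctuations, so we must follow a drift of order $1/d$ for a long time, with failure probability far below $e^{-d}$. We do so using the conditional law of the present given the configuration about $\sqrt d$ time units earlier. This random law satisfies closed equations, pathwise, to precision $o(1/d)$.

## 2. Fronts and their first correction

Let $n^i:\Sigma\to\{0,1\}$ indicate the presence of species $i$, and put $\mathbf n=(n^A,n^B,n^An^B)$. For $f:\Sigma\to\mathbb R$, write $f_x=f(\xi(x))$, and let $\nabla^if$ be the change in $f$ when species $i$ is added. Let $P$ be the operator that averages over neighbours, and put $h^i_x=(Pn^i)_x$. We write $|x|$ for the $\ell^1$ norm and $\mathbb B(x,r)$ for its balls. Vector inequalities are componentwise, and $\mathbf 1=(1,1,1)$.

### One site

Let $Q_{a^A,a^B}$ generate a single site with birth rates $a^A,a^B$. Its law is determined by $m=(u^A,u^B,w)=\mathbb E\mathbf n$, and $\dot m=\mathsf F$, where
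$$\mathsf F^i=a^i(1-u^i)-u^i+(1-\mu)w,\qquad \mathsf F^w=a^A(u^B-w)+a^B(u^A-w)-2\mu w.\tag{1}$$
For a field $m$ on $\mathbb Z^d$, $\mathsf F(m)$ denotes (1) with $a^i=\lambda Pu^i$.

The generator $Q_a=Q_{a,a}$ is reversible for $p_a=(1,a,a,a^2/\mu)/Z_a$, where $Z_a=1+2a+a^2/\mu$. We have $p_a(n^A)=G(a)$ and $G'>0$. Put $H=G^{-1}$ and $\mathbf m(u)=p_{H(u)}(\mathbf n)$. Each component of $\mathbf m$ is strictly increasing.

At the equilibrium $a=H(u)$, $m=\mathbf m(u)$, the derivatives of $\mathsf F$ with respect to the common birth rate and to $w$ are
$$\mathbf b=(1-u,\,1-u,\,2(u-w)),\qquad \mathbf c=(1-\mu,\,1-\mu,\,-2(a+\mu)).$$
They form a basis of the *symmetric* vectors, those with $X^A=X^B$. The $\mathbf b$-coordinate of such a vector is
$$[X]=\frac1{p_a(r_a)}\Big(X^A+\frac{1-\mu}{2(a+\mu)}X^w\Big),\qquad r_a=(1-n^A)\Big(1+\frac{1-\mu}{a+\mu}\,n^B\Big).\tag{2}$$

### Standing fronts

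Put $U(u)=\int_0^u(H(s)/\lambda_*-s)\,ds$. The definition of $\lambda_*$ is equivalent to $U(u_*)=0$. Hence $U>0$ on $(0,u_*)$, with nondegenerate double zeros at both ends. Let $\beta_0=\max_{[0,u_*]}(-U'')$, which lies in $(0,1)$. For $\beta>\beta_0$ define
$$J=(1-\beta)\delta_0+\tfrac\beta2e^{-|y|}dy,\qquad \Theta=\frac{\sqrt{2\beta U+U'^2}}{\beta+U''}.$$
For $\beta>1$ the measure $J$ is signed; this case is used only in Section 3.

Let $\varphi$ solve $\varphi'=\Theta(\varphi)$ with $\varphi(0)=u_*/2$. Since $\Theta$ is smooth on $[0,u_*]$ with simple zeros at the ends, $\varphi$ increases from $0$ to $u_*$, and $\varphi'\asymp e^{-c_\pm|z|}$ as $z\to\pm\infty$. The function $v=\varphi+U'(\varphi)/\beta$ satisfies $v''=v-\varphi$, so $v=\frac12e^{-|\cdot|}*\varphi$. Therefore
$$\lambda_*\,J*\varphi=H(\varphi).\tag{3}$$

### The correction

For laws $p,q$ on $\Sigma$, define the bilinear form
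$$\mathcal S_{p,q}(f,g)=\sum_i\big(p(\nabla^if)\operatorname{Cov}_q(n^i,g)+\operatorname{Cov}_p(f,n^i)\,q(\nabla^ig)\big).$$
With $a=H(u_1)$ and $b=H(u_2)$, put
$$\mathcal C_{u_1,u_2}(f,g)=\int_0^\infty\mathcal S_{p_a,p_b}(e^{tQ_a}f,e^{tQ_b}g)\,dt.\tag{4}$$
We will see that $\lambda\mathcal C/N$ is the covariance of two neighbours in local equilibrium. Define
$$\gamma(u_1,u_2)=\sum_i\mathcal C_{u_1,u_2}(\nabla^i\mathbf n,n^i),\qquad K(u_1,u_2)=[\gamma]=\frac{\mathcal C_{u_1,u_2}(r_a,n^A)}{p_a(r_a)}.\tag{5}$$
The coordinate is taken at $u_1$, and the last equality uses the symmetry between the species. The form (4) solves an invertible finite linear system. So $K$ is jointly analytic in $(u_1,u_2,\mu)$, including at $u_1=0$ and $u_2=0$.

Finally, set
$$I(\beta)=\iint K(\varphi(z),\varphi(z+y))\,\varphi'(z)\,J(dy)\,dz,\qquad \ell(\beta)=-\frac{2\lambda_*^2}{u_*^2}I(\beta).\tag{6}$$

**Proposition 2.** *For $\mu$ outside a set $\mathcal E$ as in Theorem 1, $\ell(\beta)$ is not constant on $(\beta_0,1]$.*

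**Proposition 3.** *Fix $\mu<1/2$, $\beta\in(\beta_0,1]$ and $\ell\neq\ell(\beta)$. Let $\lambda=\lambda_*+\ell/N$, with $d$ large. If $\ell>\ell(\beta)$, then (a) holds. If $\ell<\ell(\beta)$, then (b) holds and the low-density law in (c) exists.*

To deduce Theorem 1, choose $\ell(\beta_1)<\ell_1<\ell_2<\ell(\beta_2)$. Both conclusions of Proposition 3 hold at both endpoints of the interval, and hence throughout it by monotonicity. The high-density law in (c) exists because immigration only increases the process.

## 3. Proof of Proposition 2

**Step 1: removing terms independent of $\beta$.** Write $\mathcal I_\beta(k)$ for the integral in (6) with an analytic function $k$ in place of $K$. Suppose $k=\partial_1W$ with $W$ symmetric. The substitution $(z,y)\mapsto(z+y,-y)$ gives
$$\mathcal I_\beta(k)=\frac12\iint\frac{d}{dz}W(\varphi(z),\varphi(z+y))\,dz\,J(dy)=\frac{W(u_*,u_*)-W(0,0)}2.\tag{7}$$
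This identity holds for any symmetric kernel of total mass one. If instead $k=f(u_1)u_2$, then (3) gives $\mathcal I_\beta(k)=\int_0^{u_*}fH/\lambda_*$. In both cases the value does not depend on $\beta$.

Put $\delta=u_2-u_1$. The span of these two families contains $f(u_1)$ and $f(u_1)\delta$, as well as
$$\partial_1\big((f(u_1)+f(u_2))\delta^2\big)=-4f(u_1)\delta-f'(u_1)\delta^2+O(\delta^3),$$
$$\partial_1\big((f(u_1)+f(u_2))\delta^4\big)=-8f(u_1)\delta^3+O(\delta^4).$$
Removing Taylor coefficients in $\delta$ one at a time, we get $K=K_0+\kappa\,\delta^4$, with $K_0$ in the span and $\kappa$ analytic. The operator
$$\mathcal Dk(u)=(\partial_1\partial_2^3k-\partial_1^2\partial_2^2k)(u,u)$$
annihilates both families. Hence $\mathcal DK(u)=-48\,\kappa(u,u)$.

**Step 2: large $\beta$.** As $\beta\to\infty$, $\sqrt\beta\,\Theta\to\sqrt{2U}$ uniformly. With $u=\varphi(z)$ held fixed, $\sqrt\beta(\varphi(z+y)-\varphi(z))$ is therefore bounded by $C|y|$ and tends to $y\sqrt{2U(u)}$. Since $\int y^4J(dy)=24\beta$, dominated convergence gives
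$$\lim_{\beta\to\infty}\beta\big(I(\beta)-\mathcal I_\beta(K_0)\big)=-2\,\Xi(\mu),\tag{8}$$
where
$$\Xi(\mu)=\int_0^{u_*}\mathcal DK(u)\,U(u)^2\,du.\tag{9}$$
Let $\mathcal E=\{\mu:\Xi(\mu)=0\}$. For $\mu\notin\mathcal E$, (8) shows that $I$ is not constant on $(\beta_0,\infty)$.

**Step 3: analyticity.** Integration by parts in $y$ gives
$$I(\beta)=\int_0^{u_*}K(u,u)\,du+\frac\beta2\iint_{0<u<v<u_*}\big(\partial_2K(u,v)-\partial_2K(v,u)\big)\exp\Big(-\int_u^v\frac{ds}{\Theta(s)}\Big)du\,dv.$$
For complex $\beta$ near a point of $(\beta_0,\infty)$, $1/\Theta$ has positive real part on all of $(0,u_*)$. The exponential is then analytic in $\beta$ and bounded by one. So $I$ is analytic, and for $\mu\notin\mathcal E$ it is not constant on $(\beta_0,1]$.

The function $\Xi$ is analytic on $(0,\frac12)$. As $\mu\uparrow\frac12$ we have $u_*\to0$, because $a_+\le1-2\mu$. It now suffices to prove
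$$\mathcal DK(0)=\frac{1139}{32}\qquad\text{at }\mu=\tfrac12.\tag{10}$$
Indeed, $\Xi$ is then positive near $\frac12$, so its zeros cannot accumulate in $(0,\frac12]$.

**Step 4: proof of (10).** Let $\mu=\frac12$, so that $Z_a=1+2a+2a^2$. Put $W_a=1+4a+2a^2$ and $s_\pm=n^A\pm n^B$. Define
$$X_\pm(t)=\frac{\operatorname{Cov}_{p_a}(r_a,e^{tQ_a}s_\pm)}{p_a(r_a)},\qquad Y_\pm(t)=\operatorname{Cov}_{p_b}(s_\pm,e^{tQ_b}s_\pm).$$
Reversibility gives $a\,p_a(\nabla^if)=-\operatorname{Cov}_{p_a}(Q_af,n^i)$. Substitute this in (4) and change basis from $n^A,n^B$ to $s_\pm$. We get $K=K_++K_-$, where
$$K_\pm=-\frac14\int_0^\infty\Big(\frac{\dot X_\pm Y_\pm}{a}+\frac{X_\pm\dot Y_\pm}{b}\Big)dt.$$

The law $r_ap_a/p_a(r_a)$ gives mass $q=2a(1+a)/W_a$ to $B$ and the rest to $\varnothing$. Since $Q_as_-=-(1+a)s_-$, we have $X_-=-qe^{-(1+a)t}$ and $Y_-=(2b/Z_b)e^{-(1+b)t}$. Hence
$$K_-=-\frac{(1+a)(a+b+2ab)}{W_aZ_b(2+a+b)}.$$

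The variable $s_+$ is a birth-and-death chain with upward rates $2a,a$ and downward rates $1,1$. Thus $X_+=-2a^2x(t)/(W_aZ_a)$ and $Y_+=2b\,y(t)/Z_b^2$, where
$$\ddot x+(2+3a)\dot x+Z_ax=0,\qquad x(0)=3+6a+2a^2,\qquad\dot x(0)=-(2+a)Z_a,$$
$$\ddot y+(2+3b)\dot y+Z_by=0,\qquad y(0)=W_b,\qquad\dot y(0)=-(1+b)Z_b.$$
Integration by parts gives
$$K_+=-\frac{a}{W_aZ_aZ_b^2}\big(a\,x(0)W_b+(b-a)\Pi\big),\qquad\Pi=-\int_0^\infty\dot x\,y\,dt.$$
Solving the two equations in powers of $a$ and $b$, we find
$$-e^t\dot x=2+t+a\Big(5+t-\frac{t^2}2+\frac{t^3}6\Big)+\cdots,$$
$$e^ty=1+b\Big(4+t+\frac{t^2}2\Big)+b^2\Big(2-2t-\frac{t^2}2-\frac{t^3}3+\frac{t^4}{24}\Big)+\cdots.$$
Consequently
$$\Pi=\frac54+\frac{99}{16}b+\frac{13}{64}b^2+\frac{43}{16}a+\frac{415}{32}ab+O(a^2+ab^2+b^3).$$
The Taylor coefficients we need are:

| | $ab$ | $ab^3$ | $a^2b^2$ |
|---|---|---|---|
| $K_-$ | $2$ | $29/8$ | $49/4$ |
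| $K_+$ | $-5/4$ | $931/64$ | $535/64$ |
| $K$ | $3/4$ | $1163/64$ | $1319/64$ |

Finally, $H(u)=u+2u^3+O(u^4)$. So the coefficient of $u_1u_2^3$ in $K$ is $\frac{1163}{64}+2\cdot\frac34=\frac{1259}{64}$, and that of $u_1^2u_2^2$ is $\frac{1319}{64}$. Thus $\mathcal DK(0)=(6\cdot1259-4\cdot1319)/64=1139/32$. ∎

## 4. Barriers

The rest of the paper proves Proposition 3. Fix $\mu,\beta,\ell$, and put $\epsilon=\operatorname{sgn}(\ell-\ell(\beta))$. Constants may depend on these parameters, but not on $d$ or on the initial configuration. The symbol $o(1)$ refers to $d\to\infty$. We take $d$ large throughout, so that $\lambda$ is bounded away from $0$ and $1$.

Define a direction $\theta\in\mathbb R^d$ and a kernel $J_d$ by
$$\theta_k=\max\{0,\log(\beta d/k)\},\qquad J_d=\frac1N\sum_{k=1}^d(\delta_{\theta_k}+\delta_{-\theta_k}).$$
Then $|\theta\cdot y|\le|y|\log d$, and the distribution functions of $J_d$ and $J$ differ by at most $1/N$. On functions of $z=\pm\theta\cdot x+\text{const}$, the operator $P$ acts as convolution with $J_d$. This defines $\mathsf F(\Psi)$ for a profile $\Psi(z)$. Put
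$$\Gamma(z)=\lambda_*^2\int\gamma(\varphi(z),\varphi(z+y))\,J(dy).$$

The function $\zeta=N(J_d-J)*\varphi$ and its derivative are bounded uniformly in $d$, because $\varphi',\varphi''\in L^1$. By (7) with $W=u_1u_2$,
$$\int(J*\varphi)\varphi'=u_*^2/2,\qquad\int\zeta\varphi'=0.\tag{11}$$

Let $Y=\psi\,\mathbf m'(\varphi)+\tilde\psi\,(0,0,1)$ be a symmetric profile, bounded and Lipschitz uniformly in $d$. By (1) and (3), uniformly in $z$,
$$N\mathsf F\big(\mathbf m(\varphi)+Y/N\big)=\mathcal AY+(\ell J*\varphi+\lambda_*\zeta)\mathbf b+o(1),\tag{12}$$
where $\mathbf b,\mathbf c$ are evaluated at $\varphi(z)$ and
$$\mathcal AY=\lambda_*\big(J*\psi-(1+U''(\varphi))\psi\big)\mathbf b+\tilde\psi\,\mathbf c.$$

**Lemma 4.** *There are $\eta>0$, independent of $d$, and such a profile $Y$, satisfying*
$$\mathcal AY+(\ell J*\varphi+\lambda_*\zeta)\mathbf b+\Gamma=\epsilon\eta\mathbf 1.$$

*Proof.* The $\mathbf c$-coordinate of the equation determines $\tilde\psi$. The $\mathbf b$-coordinate reads $J*\psi-(1+U''(\varphi))\psi=f$, where
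$$\lambda_*f=\epsilon\eta[\mathbf 1]-\ell J*\varphi-\lambda_*\zeta-[\Gamma].$$
By (6) and (11), $\int f\varphi'=0$ exactly when
$$\epsilon\eta\int[\mathbf 1]\varphi'=(\ell-\ell(\beta))\,u_*^2/2.$$
Since $[\mathbf 1]>0$, this defines $\eta>0$.

Put $\omega_0=(\beta+U''(\varphi))\varphi'$, so that $\omega_0'=U'(\varphi)$. Define
$$\omega(z)=\omega_0(z)\int_0^z\omega_0(s)^{-2}\Big(\int_{-\infty}^sf\varphi'\Big)ds,\qquad\psi=\frac{\beta\omega-f}{\beta+U''(\varphi)}.$$
The inner integral is $O(\omega_0(s))$ at both ends, and $\omega_0\asymp e^{-c_\pm|z|}$. So $\omega$, $\psi$ and their first derivatives are bounded uniformly in $d$. Differentiation gives $\omega-\omega''=\psi$. Hence $J*\psi=(1-\beta)\psi+\beta\omega$, which yields the equation. ∎

We next add extra room in the two tails. Put $u_-=0$, $u_+=u_*$ and $\mathbf m_\pm=\mathbf m(u_\pm)$. Let $\mathcal A_\pm$ be the Jacobian at $\mathbf m_\pm$ of the spatially homogeneous symmetric system at $\lambda_*$. It maps $\mathbf m'(u_\pm)+(0,0,s)$ to $-\lambda_*U''(u_\pm)\mathbf b+s\mathbf c$. Taking $s>0$ small and rescaling, we obtain symmetric vectors $\mathbf e_\pm$ with
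$$\mathbf e_\pm\ge\mathbf 1,\qquad\mathcal A_\pm\mathbf e_\pm\le-\mathbf 1.\tag{13}$$

Let $\chi(z)$ be $0$ for $|z|\le L$, $1$ for $|z|\ge2L$, and linear in between. Define
$$\Psi_M=\mathbf m(\varphi)+\frac1N\big(Y-\epsilon M\chi\,\mathbf e_{\operatorname{sgn}z}\big).$$
As $L\to\infty$, $\mathcal A(\chi\mathbf e_{\operatorname{sgn}z})-\chi\,\mathcal A_{\operatorname{sgn}z}\mathbf e_{\operatorname{sgn}z}$ tends to zero uniformly. So, given $M_0$, we can fix $L$ such that for large $d$ and all $M\in[M_0,3M_0]$,
$$\epsilon\big(N\mathsf F(\Psi_M)+\Gamma\big)\ge(\eta/2+M\chi)\mathbf 1.\tag{14}$$

## 5. Closed equations that hold pathwise

We use the usual graphical construction. For each species, arrows occur on each directed edge at rate $\lambda/N$. Unconditional death marks occur at rate $\mu$, and marks that kill only a solitary particle occur at rate $1-\mu$. The expected number of time-ordered paths of $k$ arrows that start, or end, at a given site within time $t$ is at most
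$$(2t)^k/k!.\tag{15}$$

Let $\mathcal L$ be the generator and $V_t$ the semigroup. Let $\delta_zF$ be the largest change in $F$ caused by altering site $z$. Put $S=\lceil\sqrt d\,\rceil$. Initial configurations in Sections 5–7 are deterministic.

### Short times

**Lemma 5.** *There are $c_0,C_0>0$ such that $\delta_z(V_tF)\le\sum_xk_t(x,z)\,\delta_xF$ for local $F$, where $k_t=C_0e^{-c_0t}e^{C_0tP}$. For $t\le S+1$,*
$$\sum_ze^{|z-x|}k_t(x,z)k_t(y,z)\le Ce^{-2c_0t}(Ct/N)^{|x-y|}.\tag{16}$$

*Proof.* Couple two processes that initially differ only at $z$. Let $q_t(x)$ be the probability that they differ at $(x,t)$. A unit interval with unconditional death marks for both species at $x$, and no incoming arrow, makes them agree at $x$. A new disagreement requires an arrow from a neighbour where they differ. Hence
$$q_t\le Ce^{-c_0t}1_{\{z\}}+2C\int_0^te^{-c_0(t-s)}Pq_s\,ds.$$
Iteration proves the first claim.

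Factoring over coordinates gives
$$e^{sP}(0,x)=\prod_{j=1}^d\sum_{k\ge0}\frac{(s/N)^{2k+|x_j|}}{k!\,(k+|x_j|)!}\le(s/N)^{|x|}e^{s^2/4d}.$$
Also $e^{|z-x|}e^{sP}(x,z)\le e^{3sP}(x,z)$. These two bounds imply (16). ∎

The process $V_{t-s}F(\xi_s)$ is a martingale in $s$, with jumps at most $\sup_z\delta_z(V_{t-s}F)$. Let $c_z\le2$ be the total flip rate at $z$. The predictable quadratic variation grows at rate at most $\sum_zc_z\,\delta_z(V_{t-s}F)^2$. The same computation for two functions gives
$$|\operatorname{Cov}(F(\xi_t),\tilde F(\xi_t))|\le\int_0^t\sum_z\mathbb E[c_z(\xi_{t-r})]\,\delta_z(V_rF)\,\delta_z(V_r\tilde F)\,dr.\tag{17}$$

We use Freedman's inequality [10, 11]: a martingale started at $0$, with jumps at most $b$ and predictable quadratic variation at most $v$, exceeds $y$ with probability at most $\exp(-y^2/(2v+2by))$.

**Lemma 6.** *Let $\nu$ be the law of $\xi_t$, where $t\le S+1$. For neighbours $x,y$ and $|f|,|g|\le1$,*
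$$\operatorname{Cov}_\nu(f_x,g_y)=O(1/N),\tag{18}$$
$$\operatorname{Cov}_\nu\big((h^i_x-\nu h^i_x)f_x,\,g_y\big)=\frac1N\,\nu(f_x)\operatorname{Cov}_\nu(n^i_y,g_y)+O(N^{-5/4}).\tag{19}$$

*Proof.* The bound (18) follows from (16) and (17).

Write $h^i_x-\nu h^i_x=(n^i_y-\nu n^i_y)/N+\hat h$. By (18), the first summand contributes the main term of (19), up to $O(N^{-2})$.

By (16), $\sum_z\delta_z(V_r\hat h)^2\le Ce^{-c_0r}/N$. Freedman's inequality therefore gives $\nu(|\hat h|>N^{-1/4})\le2e^{-cN^{1/4}}$, and we may truncate $\hat h$ at $\pm N^{-1/4}$. After truncation, $\hat hf_x$ has oscillation $O(N^{-1/4})$ at $x$. It has oscillation at most $1/N$ at each of $N-1$ sites at distance two from $y$, and it depends on no other site. By (16) and (17), its covariance with $g_y$ is $O(N^{-5/4}+N^{-2})$. ∎

### All times

Let $(\mathcal F_t)$ be the filtration of the process. For an integer $j$, let $\nu^j_t$ be the conditional law of $\xi_t$ given $\mathcal F_{(j-S)^+}$. Define the random law
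$$\pi_t=(j+1-t)\,\nu^j_t+(t-j)\,\nu^{j+1}_t,\qquad j\le t\le j+1.$$
It is continuous in $t$, and its expectation is the law of $\xi_t$. For local $F$,
$$\frac d{dt}\pi_tF=\pi_t\mathcal LF+(\nu^{j+1}_t-\nu^j_t)F.\tag{20}$$

Call $(x,j)$ a *defect* if $|(\nu^{j+1}_t-\nu^j_t)F|>N^{-2}$ for some $t\in[j,j+1]$ and some indicator $F$ depending on at most three sites of $\mathbb B(x,1)$.

**Lemma 7.** *Take $k$ points $(x_l,j_l)$ such that any two with the same time coordinate are more than $N$ apart. The probability that all of them are defects is at most $e^{-kN^{20}}$.*

*Proof.* There are no defects with $j<S$, and those at time $j$ are $\mathcal F_{j+1-S}$-measurable. By successive conditioning, it suffices to treat a single $j\ge S$, conditionally on $\mathcal F_{j-S}$.

The difference in the definition of a defect is Lipschitz in $t$. So, at the cost of a factor $(CN^6)^k$, we may fix indicators $F_l$ and times on a grid of mesh $N^{-3}$ at which every difference is at least $N^{-2}/2$. Summing over $l$, we must bound the probability that
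$$\Phi(\xi_{j+1-S})-V_1\Phi(\xi_{j-S})\ge kN^{-2}/2,\qquad\Phi=\sum_lV_{s_l}F_l,\quad s_l\in[S-1,S].$$

Let $\Lambda$ be the set of at most $3k$ sites involved. For $r\le1$, we have $\delta_z(V_r\Phi)\le C\sum_{y\in\Lambda}k_{S+1}(y,z)$. At most three sites of $\Lambda$ lie within distance $N/3$ of $z$, and each entry of $e^{C_0(S+1)P}$ is bounded. The entries at larger distance sum to at most $\sum_{n>N/3}(CS)^n/n!\le1$. The same statements hold with $2C_0$ in place of $C_0$. Therefore
$$\sup_z\delta_z(V_r\Phi)\le Ce^{-c_0S},\qquad\sum_z\delta_z(V_r\Phi)^2\le Cke^{-2c_0S}.$$
Freedman's inequality gives the bound $\exp(-ckN^{-4}e^{c_0S})$, which suffices. ∎

Put $m_t(x)=\pi_t(\mathbf n_x)$ and $a^i_t(x)=\lambda\pi_t(h^i_x)$. For neighbours $x,y$, put $C^{xy}_t(f,g)=N\operatorname{Cov}_{\pi_t}(f_x,g_y)$.

Lemma 6 applies to $\nu^j_t$ by the Markov property. Its statements involve only averages of polynomials in three-site marginals. Away from defects, it therefore applies to $\pi_t$ as well. With $Q^x=Q_{a^A_t(x),a^B_t(x)}$ we have
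$$\mathcal Lf_x=(Q^xf)_x+\lambda\sum_i(h^i_x-\pi_th^i_x)(\nabla^if)_x.$$
Substituting in (20) gives, away from defects,
$$\dot m_t=\mathsf F(m_t)+\frac{\mathcal R_t}N,\qquad\mathcal R_t(x)=\frac\lambda N\sum_{y\sim x}\sum_iC^{xy}_t(\nabla^i\mathbf n,n^i)+O(1/N),\tag{21}$$
$$\dot C^{xy}_t(f,g)=C^{xy}_t(Q^xf,g)+C^{xy}_t(f,Q^yg)+\lambda\mathcal S_{p^x,p^y}(f,g)+O(N^{-1/4}).$$
Here $p^x,p^y$ are the one-site marginals of $\pi_t$. By (18), $C^{xy}_t$ is bounded, and $|\mathcal R_t|\le C_1$ for a constant $C_1$.

For $u\in[0,u_*]$, let
$$\operatorname{dev}_t(x,u)=|m_t(x)-\mathbf m(u)|+\sum_i|a^i_t(x)-H(u)|.$$
The chains $Q_a$, $0\le a\le1$, mix at a uniform exponential rate, and $C^{xy}_t$ vanishes when either argument is constant. Suppose there is no defect at $x$ or $y$ during $[t-\tau,t]$. Then Duhamel's formula gives, for all $u_1,u_2\in[0,u_*]$,
$$|C^{xy}_t-\lambda\mathcal C_{u_1,u_2}|\le Ce^{-c\tau}+CN^{-1/4}+C\int_{t-\tau}^t\big(\operatorname{dev}_s(x,u_1)+\operatorname{dev}_s(y,u_2)\big)ds.\tag{22}$$

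Finally, after enlarging $C_1$, we always have
$$0\le m_t(x)\le\mathbf m_++\frac{C_1}N\mathbf 1\qquad(t\ge S).\tag{23}$$
To see this, start from all $AB$. By (18), up to time $S+1$ the vector $\mathbb E\mathbf n_0$ solves the homogeneous system at $\lambda_*$ with error $O(1/N)$. The unperturbed system is cooperative, so its solution from $\mathbf 1$ decreases to the largest equilibrium $\mathbf m_+$. This equilibrium is exponentially stable by (13). Hence $\mathbb E\mathbf n_0=\mathbf m_++O(1/N)$ on $[S-1,S+1]$. Attractiveness and the Markov property now give (23).

## 6. The favoured phase invades

Fix $M_0\ge2\sup_d\|Y\|_\infty+\|\Gamma\|_\infty+C_1$, and then fix $L$ as in (14). Put
$$D=N^{10},\qquad T=N^{13},\qquad R=N^{14}.$$
Call $x$ *good* at time $t$ if
$$\epsilon\,(m_t(x)-\mathbf m_\epsilon)\ge-2M_0\mathbf e_\epsilon/N.$$

**Lemma 8.** *Let $t_0\ge S$ be an integer, and suppose there is no defect in $\mathbb B(x,R)\times[t_0,t_0+T)$. Suppose every $y\in\mathbb B(x,R)$ with $\theta\cdot(y-x)\ge D$ is good at time $t_0$. Then all of $\mathbb B(x,D)$ is good throughout $[t_0+T/2,t_0+T]$. The same holds with $-\theta$ in place of $\theta$.*

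*Proof.* Take $x=0$. Let $M(t)$ decrease linearly from $3M_0$ to $M_0$ during $[t_0,t_0+T/2]$, and then stay constant. Define
$$z_t(y)=\epsilon\big(\theta\cdot y-2D+(t-t_0)N^{-2}\big),\qquad\Psi_t(y)=\Psi_{M(t)}(z_t(y)),$$
$$\sigma_t(y)=e^{C_2(t-t_0)+|y|-R+10},\qquad\Delta_t=\epsilon(m_t-\Psi_t)+\sigma_t\mathbf 1,$$
where $C_2$ is a large constant. Note that $\partial_t\Psi_t=O(N^{-2})$.

It suffices to show that $\Delta>0$ up to time $t_0+T$. Indeed, in the region named in the conclusion, $M=M_0$, $\epsilon z_t\ge D$ and $\sigma_t\le e^{-R/2}$. There $\Delta>0$ implies goodness, because $\|Y\|_\infty\le M_0/2$.

*Initial and boundary values.* If $|y|\ge R-5$, then $\Delta>0$ at all times because of $\sigma$. Consider any other $y$ at time $t_0$.

- If $\theta\cdot y<D$, then $\epsilon z<-D$, and $\Delta>0$ by (23).
- If $\theta\cdot y\ge D$ and $\epsilon z\ge2L$, then $y$ is good, and $\Delta>0$ because $\mathbf m$ is increasing and $M=3M_0$.
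- If $\theta\cdot y\ge D$ and $\epsilon z\le2L+1$, then $y$ is good while $\mathbf m(\varphi(z))$ is bounded away from $\mathbf m_\epsilon$ in every component.

In particular,
$$\Delta_{t_0}(y)\ge c\mathbf 1\qquad\text{when }|z_{t_0}(y)|\le2L+1.\tag{24}$$

*A first contact lies near the centre of the front.* Suppose that a component $\Delta^k$ first vanishes at $(y,t)$. Underline the quantities in (1) when they are evaluated at $\Psi_t$. We claim that at $(y,t)$,
$$\epsilon\big(\mathsf F^k(m)-\mathsf F^k(\Psi)\big)\ge-C\sigma-O(N^{-2}).$$
For $k=i\in\{A,B\}$ this follows from $\Delta\ge0$ and the identity
$$\mathsf F^i(m)-\mathsf F^i(\Psi)=(a^i-\underline a)(1-\underline u)-(1+a^i)(u^i-\underline u)+(1-\mu)(w-\underline w).\tag{25}$$

For $k=w$, the nonlinear terms are products of a birth rate $a$ with a difference $v=u-w$. Both factors are nonnegative for $m$. For $\Psi$ they equal $H(\varphi)$ and $H(\varphi)/Z_{H(\varphi)}$ up to $O(1/N)$, so $\underline a\,\underline v=\underline a^+\underline v^++O(N^{-2})$. The claim follows because $a^+v^+$ is increasing and locally Lipschitz.

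The left derivative of $\Delta^k$ at the contact is nonpositive. With $C_2$ large, (14) and (21) therefore give
$$0\ge N\sigma+\eta/2+M\chi(z)+\epsilon\big(\mathcal R^k_t(y)-\Gamma^k(z)\big)-o(1),\qquad z=z_t(y).\tag{26}$$
Since $|\mathcal R^k-\Gamma^k|\le M_0$, this forces $|z|<2L$ and $\sigma_t(y)=O(1/N)$.

*At the contact the process is in local equilibrium.* Fix a large $\tau$, and let $\mathcal T=[\max(t_0,t-\tau),t]$. During $\mathcal T$ and near $y$, the quantities $\sigma$, $\dot m-\mathsf F(m)$ and $\mathsf F(\Psi)$ are all $O(1/N)$. Since $\Delta\ge0$, we obtain
$$\dot\Delta^i\ge-C\Delta^i+c\,(P\Delta^i+\Delta^w)-o(1)\quad\text{on }\mathbb B(y,1),\tag{27}$$
$$\dot\Delta^w\ge-C\Delta^w+c\,(\Delta^A+\Delta^B)-o(1)\quad\text{at }y.\tag{28}$$
The first comes from (25). For the second, write $av-\underline a\,\underline v=(a-\underline a)v+\underline a(v-\underline v)$. Here $v\ge0$, and $\underline a\ge c$ because $|z|<2L$.

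We use the following consequence of Gronwall's inequality. Suppose $X_1,X_2\ge0$, $\dot X_1\ge-CX_1+cX_2-o(1)$ on $\mathcal T$, and $X_1(t)=o(1)$. Then $\sup_{\mathcal T}X_1=o(1)$ and $\int_{\mathcal T}X_2=o(1)$.

Apply this first to the vanishing component. By (24), we must have $t-t_0>\tau$, so $\mathcal T$ has length $\tau$. Our functions are uniformly Lipschitz in time, so a small integral over $\mathcal T$ implies a small supremum. Repeated use of (27) and (28) now shows that all components of $\Delta(y)$, and also $P\Delta^i(y)$, are $o(1)$ on $\mathcal T$. Averaging (27) over the neighbours of $y$ gives the same for $P^2\Delta^i(y)$ and $P\Delta^w(y)$.

It follows that, uniformly for $s\in\mathcal T$,
$$\operatorname{dev}_s\big(y,\varphi(z_t(y))\big)+\frac1N\sum_{y'\sim y}\operatorname{dev}_s\big(y',\varphi(z_t(y'))\big)=o(1).$$
By (21), (22) and the convergence $J_d\to J$, we get $|\mathcal R_t(y)-\Gamma(z)|\le Ce^{-c\tau}+o(1)$. Choose $\tau$ with $Ce^{-c\tau}<\eta/4$. For large $d$ this contradicts (26). ∎

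## 7. From low density to vacancy

Define
$$\mathcal H=\{y\in\mathbb B(0,2R):\theta\cdot y\ge D/2\},\qquad T_1=S+T.$$

**Lemma 9.** *Let $\epsilon=-1$. If $\xi_0$ is vacant on $\mathcal H$, or on $-\mathcal H$, then $\mathbb P(\xi_{T_1}(0)\ne\varnothing)\le Ce^{-cD}$.*

*Proof.* By symmetry, consider $\mathcal H$. A site $y\in\mathbb B(0,R)$ with $\theta\cdot y\ge D$ is at distance at least $D/(2\log d)$ from $\mathcal H^c$. By (15), it is good at time $S$. By Lemmas 7 and 8, outside an event of probability $e^{-D}$,
$$\nu^j_t(n^i_y)\le C/N\qquad\text{for }|y|\le D,\ \ T_1-D\le t\le T_1,\ \ j=\lceil t\rceil-1.\tag{29}$$

Let $\bar u_t(y)=\mathbb E(n^A_y+n^B_y)$ and $\bar w_t(y)=\mathbb E(n^A_yn^B_y)$ at time $t$. Directly from the rates,
$$\partial_t\bar u\le\lambda P\bar u-\bar u+2\bar w,\qquad\partial_t\bar w\le\mathbb E(h^An^B+h^Bn^A)-2\mu\bar w.$$
Condition on $\mathcal F_{j-S}$, and split each product into a product of means and a covariance. Use (29) for the means and (17) for the covariance, noting that $\mathbb Ec_z\le(\bar u+P\bar u)(z)$. In the region (29) we obtain
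$$\mathbb E(h^A_yn^B_y+h^B_yn^A_y)\le\frac CNP\bar u_t(y)+2e^{-D}+\frac2N\sum_{y'\sim y}\int_0^{S+1}\sum_z(\bar u+P\bar u)_{t-r}(z)\,k_r(y,z)k_r(y',z)\,dr.\tag{30}$$

Choose $0<\alpha<\min(c_0,\mu)$ small and then $\Omega>2$ large, independently of $d$, so that $(\lambda e^\alpha-1+\alpha)\Omega+4<0$. Put
$$g_t(y)=e^{-\alpha(t-T_1+D)}+e^{\alpha(|y|-D)}.$$
We claim that $\bar u<\Omega g$ and $\bar w<2g$ up to time $T_1$. This is immediate if $t\le T_1-D$ or $|y|\ge D$.

Consider a first contact, and note that $\partial_tg\ge-\alpha g$. If $\bar u=\Omega g$ there, then
$$\partial_t\bar u\le\big((\lambda e^\alpha-1)\Omega+4\big)g<-\alpha\Omega g,$$
which is impossible. If $\bar w=2g$, use $g_{t-r}(z)\le e^{\alpha r+\alpha|z-y|}g_t(y)$ together with (16). The right side of (30) is then $O(g/N)$. Thus $\partial_t\bar w\le(O(1/N)-4\mu)g<-2\alpha g$, which is also impossible.

Hence $\bar u_{T_1}(0)\le2\Omega e^{-\alpha D}$. ∎

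## 8. Stability of the two phases

We need a version of Toom's theorem with explicit dependence on $d$. The loop erasure in its proof is modelled on the Toom cycles of Swart, Szabó and Toninelli [15].

Call $n$ the *level* of $(x,n)\in\mathbb Z^d\times\mathbb N_0$. A set is *separated* if any two of its points on the same level are more than $4R$ apart.

**Lemma 10.** *Let $\mathcal Z$ and $E$ be random subsets of $\mathbb Z^d\times\mathbb N_0$. Call the points of $E$ errors. Assume:*

*(i) $\mathbb P(\Lambda\subset E)\le e^{-N^9|\Lambda|}$ for every finite separated $\Lambda$.*

*(ii) If $(x,n)\in\mathcal Z\setminus E$, then $n\ge1$, and $\mathcal Z$ contains points $(x+y_+,n-1)$ and $(x-y_-,n-1)$ with $y_\pm\in\mathcal H$.*

*Then $\mathbb P((x,n)\in\mathcal Z)\le e^{-N}$. Suppose also:*

*(iii) For each $v\in\mathcal Z\cap E$ on a level $j\ge1$, there are distinct errors $v=v_0,\dots,v_r$ on level $j$ forming a separated set, and a point $v_{r+1}\in\mathcal Z$ on level $j-1$, with consecutive spatial distances at most $9R$.*

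*Then $\mathbb P((x,n)\in\mathcal Z)\le e^{-n}$.*

*Proof.* Let $E'$ be a maximal separated subset of $E\cap\mathcal Z$. Given $(x,n)\in\mathcal Z$, we build a closed walk from this point, with some positions marked. Begin with the trivial walk, marked. For $j=n,n-1,\dots,0$, perform the following operations. A star denotes a mark.

1. Replace each marked error $v$ on level $j$ by $v,\tilde v^*,v$, where $\tilde v\in E'$ is on the same level and within distance $4R$.
2. While two marks on level $j$ sit at the same point, delete the part of the walk between them and keep one mark.
3. Replace each marked non-error $v$ on level $j$ by $v,v_+^*,v_-^*,v$, where $v_\pm$ are the points given by (ii).

At the end there is at least one mark, and the marks are distinct points of $E'$.

Call a step *forward* if it increases $\theta\cdot x$ by at least $D/2$. In operation 3, the steps $v\to v_+$ and $v_-\to v$ are both forward. The marks divide the closed walk cyclically into segments. Each segment has at most one non-forward step when it is created. It gains at most one more at each end, in operation 1. Operation 2 only deletes whole segments.

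So a walk with $k$ marks has at most $3k$ non-forward steps. Every step has spatial length at most $9R$. If the walk has $l$ steps, the fact that it is closed gives
$$(l-3k)D/2\le27kR\log d,\qquad\text{hence}\qquad l\le N^5k.\tag{31}$$

Under (iii), add a fourth operation. If $j\ge1$ and operation 3 created no mark, pick a mark $v$ on level $j$. Replace it by $v_0,\dots,v_r,v_{r+1},v_r,\dots,v_0$, all marked. The new segments have one step each, so (31) still holds. The final walk now reaches level $0$, so $l\ge2n$.

The errors marked by the fourth operation form a separated set, and each is marked at most twice by it. The other final marks are distinct points of $E'$. In both cases, therefore, the marks are errors and contain a separated set of size at least $k/3$.

There are at most $2^{l+1}(3|\mathbb B(0,9R)|)^l\le e^{N^2l}$ marked walks of length $l$. By (i) and (31), the probability of obtaining one of length at least $l_0\ge1$ is at most
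$$\sum_{l\ge l_0}e^{N^2l-N^4l/3}\le e^{-Nl_0}.$$
Both conclusions follow. ∎

### Proof of Proposition 3 when $\ell>\ell(\beta)$

Start from all $AB$. Let $\mathcal Z$ consist of the points $(x,n)$ such that $x$ is not good at time $S+nT$. By the proof of (23), $\mathcal Z$ has no point on level $0$.

Call $(x,n)$, $n\ge1$, an error if there is a defect in $\mathbb B(x,R)\times[S+(n-1)T,S+nT)$. Lemma 7 and a union bound give (i), and Lemma 8 gives (ii).

So the origin is good at each time $S+nT$ with probability at least $1-e^{-N}$. Recall that $\mathbb Em_t(0)=\mathbb E\,\mathbf n(\xi_t(0))$. Letting $n\to\infty$ and using (23), we find that the mean of $\mathbf n$ under the upper invariant law is $\mathbf m_++O(1/N)$. This proves (a).

### Proof of Proposition 3 when $\ell<\ell(\beta)$

Start with each site independently $AB$ with probability $p=e^{-N^9}$, and vacant otherwise. Let $\mathcal Z=\{(x,n):\xi_{nT_1}(x)\ne\varnothing\}$. The errors on level $0$ are the initially occupied sites. For $n\ge1$, call $(x,n)$ an error if either of the following occurs during $((n-1)T_1,nT_1]$:

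- A time-ordered path of arrows leads from outside $\mathbb B(x,2R)$ to $x$.
- For one of the two signs, the process started at time $(n-1)T_1$ with $x\pm\mathcal H$ vacant and $AB$ elsewhere occupies $x$ at time $nT_1$.

The union of these events depends only on the death marks in $\mathbb B(x,2R)$ and the arrows into that ball, during this time interval. By (15) and Lemma 9, it has probability at most $\frac12e^{-N^9}$. This gives (i), and attractiveness gives (ii).

For (iii), trace the ancestry of a particle at $(x,nT_1)$ back to an occupied site $x'$ at time $(n-1)T_1$. Put $x_0=x$. As long as $x'\notin\mathbb B(x_i,4R)$, let $x_{i+1}$ be the site that follows the backward path's last visit to $\mathbb B(x_i,4R)$. The procedure stops at some $x_q$.

The sites $x_i$ are pairwise more than $4R$ apart, and consecutive ones are at distance $4R+1$. For $i<q$, the point $(x_i,n)$ is an error of the first kind. So the sites $x_0,\dots,x_{\max(q-1,0)}$, followed by $x'$, verify (iii).

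Lemma 10 now gives $\mathbb P(\xi_{nT_1}(x)\ne\varnothing)\le e^{-n}$. The density grows by a bounded factor between block times, so it decays exponentially. By attractiveness, the same holds for every smaller initial density.

A given finite set $\Lambda$ is initially filled with $AB$'s with probability $p^{|\Lambda|}$. So a population started in $\Lambda$ occupies any given site at time $nT_1$ with probability at most $p^{-|\Lambda|}e^{-n}$. By (15), it has travelled farther than $20nT_1$ with probability at most $|\Lambda|e^{-n}$. Only polynomially many sites lie closer than that, so the extinction time has an exponential tail. This proves (b).

Finally, add immigration and start from the empty configuration. Declare $(x,n)$ an error also when an immigration mark occurs in $\mathbb B(x,2R)$ during its time interval. For a sufficiently small immigration rate, (i) and (ii) still hold. The law of this process increases to a stationary law, whose density is at most $e^{-N}$ by Lemma 10. This completes the proof of Proposition 3, and hence of Theorem 1. ∎
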